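\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\FS}{\omega_{FS}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title{$\pi_1$ and rational connectedness of Hamiltonian $S^1$ manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed symplectic manifold $F$ is shown to be the minimum of a rationally connected Hamiltonian $S^1$ manifold if and only if $\pi_1(F)$ is finite. The same condition is necessary and sufficient for some $F\times\CP^N$ to be birationally cobordant to a rationally connected manifold. Thus, up to stable birational equivalence, the fundamental group is the only obstruction to symplectic rational connectedness.
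\end{abstract}

\maketitle

A theorem of H.~Li \cite{Li} says that a closed connected Hamiltonian $S^1$ manifold, its minimum, its maximum and its symplectic quotients all have the same fundamental group. In particular, $\pi_1$ is invariant under \emph{birational cobordism} \cite{GS,HLR}, the equivalence relation which identifies the regular quotients of a semifree Hamiltonian circle action. For algebraic actions these spaces share much more: if one of them is rationally connected, then all of them are. Following Hu, T.-J.~Li and Ruan \cite{HLR}, call a closed symplectic manifold \emph{rationally connected} if it has a nonzero genus zero Gromov--Witten invariant with at least two point insertions. Pieloch \cite{P} proved that such a manifold has finite fundamental group. By Li's theorem, this restriction passes to the minimum of any Hamiltonian circle action on it. We show that the minimum is subject to no other restriction.

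\begin{theorem}\label{main}
Let $(F,\omega_F)$ be a closed connected symplectic manifold, and let $k\ge2$. The following are equivalent.
\begin{enumerate}
\item $\pi_1(F)$ is finite.
\item $(F,\omega_F)$ is the minimum of a closed connected semifree Hamiltonian $S^1$ manifold $M$ which has a nonzero $k$-point genus zero invariant $\langle\pt,\dots,\pt\rangle^M_A$.
\item For some $N$, the manifold $F\times\CP^N$, with a product form, is birationally cobordant to a rationally connected manifold.
\end{enumerate}
\end{theorem}

\begin{remark}
Uniruledness is a birational cobordism invariant \cite{HLR}. It is suggested in \cite{HLR} that rational connectedness is one too; see also \cite{LR}. Theorem~\ref{main} shows that this fails as badly as $\pi_1$ allows. Let $F$ be a K3 surface, or any simply connected projective manifold of general type. No chain of rational curves joins two general points of $F\times\CP^N$, so its invariants with two point insertions vanish. Yet for suitable $N$ it is birationally cobordant to a rationally connected manifold.

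Every finite group is the fundamental group of some $F$ \cite{G}, and hence of a rationally connected symplectic manifold, as asked in \cite[Question 1.4]{P}. For related recent work, see \cite{FOP} on the order of the fundamental group, and \cite{C} on birational invariants coming from quantum cohomology.
\end{remark}

The proof of (1)$\Rightarrow$(2) has two parts. We start with a circle action whose quotients are products $F\times Y$, and perform flips along families of \emph{isotropic} spheres. Such flips exist in abundance, and they kill so much rational homotopy that the quotient eventually receives a sphere having nonzero intersection number with a fiber $Y$. We then use this sphere to place a ruled submanifold in the maximum, blow it up, and compute one invariant by localization.

We take $S^1=\R/\mathbb Z$, write $H$ for moment maps, and put $m=\dim_\C F$. The form $\FS$ gives a line area $1$, and $\xi$ is the positive generator of $H^2(S^2)$ or of $H^2(\CP^2)$. The function $\mu:\CP^N\to[0,1]$ generates the semifree action whose minimum is a point and whose maximum is a hyperplane. Cuts are the symplectic cuts of \cite{Le}. Gromov--Witten invariants are those of \cite{HS}. We take curve classes modulo torsion, which is enough for proving nonvanishing.

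The first two lemmas are known.

\begin{lemma}\label{NR}
\textup{(Universal connections, \cite{NR})} For each $d$ there is an $N_d$ such that, for $N\ge N_d$, every closed $2$-form with integral class on a closed $d$-manifold is the pullback of $\FS$ by a smooth map to $\CP^N$.
\end{lemma}

Let $J$ be an invariant tame almost complex structure on a closed semifree Hamiltonian $S^1$ manifold. Applying $J$ to the generator of the action gives a Morse--Bott gradient-like flow. The orbit of a flow line closes up to a $J$-holomorphic \emph{gradient sphere}. Its class depends only on the fixed components containing its poles. Its area is the difference of the values of $H$ there, and its Chern number is the sum of the weights at the lower pole minus the sum at the upper pole. Each component of an $S^1$-fixed stable map either lies in the fixed set, or covers a gradient sphere and has special points only at the poles. (See \cite{MT}.)

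\begin{lemma}\label{loc}
\textup{(Virtual localization, \cite[Theorem 5.13 and \S5.3]{Hi}; also \cite{CL})} Let $\mathcal M$ be the space of $k$-pointed genus zero stable maps in class $A$, and suppose that its virtual dimension is $k\dim M$. If $x_1,\dots,x_k$ are fixed points, with equivariant Poincar\'e duals $[x_i]$, then
$$\langle\pt,\dots,\pt\rangle^M_A=\int_{[\mathcal M^{S^1}]^{vir}}\frac{\prod_i ev_i^*[x_i]}{e(N^{vir})}.$$
\end{lemma}

Our flip is based on a variant of the familiar relation between $T^*S^3$ and the threefold node (compare \cite{STY}). View the quaternions $\mathbb H$ as $\C^2$ by right multiplication, and write $T^*S^3=\{(q,p)\in\mathbb H^2: |q|=1,\ \langle p,q\rangle=0\}$. Let $\lambda\in U(1)$ act on $T^*S^3$ by $(q\lambda^{-1},p\lambda^{-1})$, and on $\mathbb H\times\C$ by $(z\lambda^{-1},\lambda^2w)$.

\begin{lemma}\label{model}
There is an equivariant diffeomorphism
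$$\Psi:\{(z,w):|z|>|w|\}\longrightarrow\{(q,p): p\notin-\R_{\ge0}\,qi\}$$
with $\Psi^*\langle p,dq\rangle=\langle zi,dz\rangle+\langle iw,dw\rangle$ and $|p|=|z|^2$.
\end{lemma}

\begin{proof}
Put $y=\sqrt{|z|^2-|w|^2}+wj$, so that $|y|=|z|$, and set $q=zy/|z|^2$, $p=ziy$. The action sends $y$ to $\lambda y\lambda^{-1}$, which gives equivariance. Also
$$\langle p,dq\rangle=\langle zi,dz\rangle+\langle iy,dy\rangle=\langle zi,dz\rangle+\langle iw,dw\rangle.$$
Finally, $\bar qp=\bar yiy$ and $z=q\bar y$, and the Hopf map $y\mapsto\bar yiy$ takes $\R_{>0}+\C j$ diffeomorphically onto $\operatorname{Im}\mathbb H\setminus(-\R_{\ge0}\,i)$.
\end{proof}

Fix an open round ball $U_0$ whose closure lies in a Darboux chart of $F$. A \emph{layer} consists of two connected semifree Hamiltonian $S^1$ manifolds $W$ and $V$ with the following structure.
\begin{itemize}
\item Their moment maps are proper maps onto one interval $(-\infty,t_+)$, where $t_+>0$, and have finitely many critical values.
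\item $\overline U_0\times V$ is embedded in $W$ with codimension zero, preserving the action, the form and $H$.
\item Over $H\le0$, this embedding extends to an isomorphism $F\times V\cong W$, and $V=\prod_i(\CP^{N_i},a_i\FS)\times S^1\times(-\infty,0]$, with the circle acting on $S^1$ only.
\end{itemize}
We denote the layer by $W$, and call $t_++\sum a_i$ its \emph{size}. Let $X(W)$ and $X(V)$ be the quotients at a level above all critical values, and put
$$X^\circ(W)=X(W)\setminus(U_0\times X(V)).$$
The submanifolds $\{x\}\times X(V)$, $x\in U_0$, are the \emph{fibers} of $X(W)$. The simplest layer is $W_0=F\times S^1\times(-\infty,t_+)$, for which $X^\circ(W_0)=F\setminus U_0$.

\begin{lemma}\label{flip}
Let $W$ be a layer, $B$ a torus (possibly a point), and $g:B\times S^2\to X^\circ(W)$ any map. There are a layer $W'$, a product $P$ of projective spaces, a map $\beta:\CP^2\to P$, and maps
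$$X^\circ(W)\times P\longleftarrow O\longrightarrow X^\circ(W')$$
with the following properties. The left map is a $(2m+2)$-connected inclusion. The set $O$ contains $\partial U_0\times X(V)\times P$, and the right map identifies this with $\partial U_0\times X(V')$. The map $(g,\beta|_{S^2})$ is homotopic to a map into $O$ whose composite with the right map extends over $B\times\CP^2$. The increase in size can be made arbitrarily small, and $\dim W'$ arbitrarily large.
\end{lemma}

\begin{proof}
\emph{Making the spheres isotropic.} We may assume that $g$ is smooth and misses the boundary. Choose $t_*$ and a small $a_1>0$ such that $[t_*-a_1,t_*+a_1]$ lies in $(0,t_+)$ and above all critical values. Let $\sigma=g_*[\pt\times S^2]$. By the Duistermaat--Heckman theorem, the reduced area $\omega_t(\sigma)$ is affine in $t$, with an integer slope which we write as $d_1-2$. Choose integers $d_2,d_3$ and small $a_2,a_3>0$ with
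\begin{equation}\label{deg}
d_1+d_2+d_3=-4,\qquad \omega_{t_*}(\sigma)+a_1d_1+a_2d_2+a_3d_3=0.
\end{equation}
This is possible because, for fixed $a_3$, the solution $a_2$ tends to $a_3$ as $d_2\to\infty$.

Let $N$ be large, and give the factors of $P=(\CP^N)^3$ the forms $2a_1\FS$, $a_2\FS$, $a_3\FS$. Let the circle act on $W\times P$ through $W$. Cut at $H+2a_1\mu\le t_*+a_1$, where $\mu$ is taken on the first factor of $P$, and keep the part where $H<t_*+a_1$. Do the same to $V$. This gives a layer $W^+$, with one new critical level $t_*-a_1$, where the nonzero weights are $1$ and $-1$. For $t$ near $t_*$ its quotient is $Q=X(W)\times P$, and a line in the first factor of $P$ has area $a_1+t_*-t$. So the area of the class $(\sigma,d_1,d_2,d_3)$ is $-2(t-t_*)$.

Let $B^\sharp=B\times B$, with a constant integral symplectic form $\eta$ vanishing on $B=B\times\pt$. Extend $g$ to $S=B^\sharp\times S^2$ by projection. Write $[g^*\omega_{t_*}]=b_0+\omega_{t_*}(\sigma)\xi$ with $b_0\in H^2(B^\sharp;\R)$. For a large integer $L$, the constant form $\omega_B$ in the class $b_0+a_3L[\eta]$ is symplectic. Choose $g_1,g_2:S\to\CP^N$ pulling $[\FS]$ back to $d_1\xi$ and $d_2\xi$, with $g_2$ an embedding. By \eqref{deg}, the form
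$$a_3^{-1}\bigl(\omega_B-g^*\omega_{t_*}-a_1g_1^*\FS-a_2g_2^*\FS\bigr)$$
has the integral class $L[\eta]+d_3\xi$. By Lemma~\ref{NR} it equals $g_3^*\FS$ for some $g_3$. Then $(g,g_1,g_2,g_3)$ embeds $S$ in $Q$, and the reduced form at level $t_*$ pulls back to $\omega_B$. On $B\times S^2$ this embedding is homotopic to $(g,\beta|_{S^2})$, where $\beta:\CP^2\to P$ has degrees $(d_1,d_2,d_3)$.

\emph{A normal form.} Let $\widehat S\subset W^+$ be the circle bundle over $S$ at level $t_*$. The symplectic form has constant rank on $\widehat S$. The symplectic normal bundle of $\widehat S$ descends to a complex bundle $\nu$ on $S$, and $TQ|_S\cong TB^\sharp\oplus(TS^2\otimes_\R\C)\oplus\nu$. Thus $\nu$ has rank $3N+O(1)$, and degree $-4N+O(1)$ on $S^2$. The bundles $\mathcal O(-1)$ and $\mathcal O(-2)$ form a basis of $K(S)$ over $K(B^\sharp)$. Hence
\begin{equation}\label{nu}
\nu\cong \bigl(E_1\otimes\mathcal O(-1)\bigr)\oplus\bigl(E_2\otimes\mathcal O(-2)\bigr),
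\end{equation}
where $E_1,E_2$ come from $B^\sharp$ and have ranks $r_1=2N+O(1)$ and $r_2=N+O(1)$. For large $N$ we are in the stable range, so these are actual bundles and \eqref{nu} is an isomorphism.

Consider
$$R_0=(T^*S^3\times\C^{r_1}\times\C^{r_2})/\pm1,\qquad R_1=(\mathbb H\times\C\times\C^{r_1}\times\C^{r_2})/\pm1.$$
Here $\lambda\in U(1)$ acts as in Lemma~\ref{model}, and by $(\lambda b,\lambda^2c)$ on the last two factors. The symplectic forms are $1/2\pi$ times the differentials of the Liouville forms. Our circle is $U(1)/\pm1$, and its moment map on $R_1$ is
$$h=\tfrac12\bigl(-|z|^2+2|w|^2+|b|^2+2|c|^2\bigr).$$
The group $G=S^1\times U(r_1)\times U(r_2)$ acts on both spaces. The map $\Psi$ identifies $R_1\setminus\{|z|\le|w|\}$ with $R_0\setminus\{p\in-\R_{\ge0}\,qi\}$, preserving the $G$-moment maps. Both deleted sets lie in $\{h\ge0\}$.

Let $\mathcal P\to B^\sharp$ be a principal $G$-bundle with a connection. Minimal coupling with $\omega_B$ makes $\mathcal P\times_GR_0$ symplectic wherever the $G$-moment map is small. The submanifold $\mathcal P\times_G\R P^3$ is a circle bundle over $B^\sharp\times S^2$, and the form restricts on it to $\omega_B$. The reduced area of $S^2$ is $-2h$, as in $W^+$, so this circle bundle has the same degree on $S^2$ as $\widehat S$. Choose the $S^1$ part of $\mathcal P$ to make the two circle bundles isomorphic, and choose the unitary parts to be the frame bundles of $E_1$ and $E_2$. Then the symplectic normal bundles agree by \eqref{nu}. The equivariant constant rank embedding theorem \cite[Theorem 2.2]{SL} identifies a neighborhood of $\widehat S$ with
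$$\mathcal P\times_G\{|p|+|b|^2+|c|^2<\epsilon\},\qquad H=t_*+h.$$
For small $\epsilon$ this neighborhood misses $\overline U_0\times V^+$.

\emph{The flip.} Let $0<\delta\ll\epsilon$, and cut $R_1$ at $|z|^2+|b|^2\ge\delta/2$. This blows up the singular locus $z=b=0$, and gives the smooth manifold
$$\widetilde R_1=\mathcal O_{\mathbb P(\mathbb H\oplus\C^{r_1})}(-2)\times\C\times\C^{r_2}.$$
The circle acts semifreely on $\widetilde R_1$, with fixed components $\mathbb P(\mathbb H)$ and $\mathbb P(\C^{r_1})$ at the levels $-\delta/4$ and $\delta/4$. In the region $h<\delta$, the spaces $R_0$ and $\widetilde R_1$ are identified outside the sets
$$h\ge-\delta/4,\qquad |p|+|b|^2+|c|^2\le3\delta,$$
where $|p|$ is read as $|z|^2$ in $\widetilde R_1$. The function $h$ is proper on these sets, and the $G$-moment map is small there. So we can restrict $W^+$ to $H<t_*+\delta$ and replace $R_0$ by $\widetilde R_1$ in the associated bundle. The result is the layer $W'$.

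\emph{The extension.} Work at the level $h=\delta/2$. The quotient of $\mathcal P\times_GR_0$ is a vector bundle over $S$, as one sees by solving $h=\delta/2$ for the component of $p$ along $qi$. The surgery takes place inside a disk bundle of radius $O(\sqrt\delta)$. Let $O$ be the complement of this disk bundle in $X^\circ(W)\times P$. Its inclusion is $(2m+2)$-connected for large $N$, and $O$ is also a subset of $X^\circ(W')$.

Since $r_1$ is large, $E_1\otimes\mathcal O(-1)$ has a nowhere zero section $\zeta$ over $B\times\CP^2$. For $0\le s\le\epsilon/4$, the conditions
$$|z|^2=s,\quad w=0,\quad c=0,\quad b\in\R_{>0}\,\zeta,\quad |b|^2=s+\delta$$
define a homotopy of maps $B\times S^2\to X^\circ(W')$. At $s=\epsilon/4$ the map lies in $O$ and is a section of the above vector bundle, so it is homotopic in $X^\circ(W)\times P$ to $(g,\beta|_{S^2})$. At $s=0$ it is the map to $\mathbb P(E_1)$ defined by $\zeta$, which extends over $B\times\CP^2$.
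\end{proof}

The next lemma says what such extensions do to rational homotopy.

\begin{lemma}\label{hur}
Let $K$ be the telescope of a sequence $K_0\to K_1\to\cdots$ of simply connected CW complexes, and let $s\ge3$. Suppose that for every $j$, every torus $B$ of dimension at most $s-3$, and every $g:B\times S^2\to K_j$, there are $l\ge j$, a simply connected $P$, a map $\beta:\CP^2\to P$, and an extension $K_l\times P\to K_{l+1}$ of $K_l\to K_{l+1}$, such that the composite
$$B\times S^2\xrightarrow{(g,\beta)}K_l\times P\longrightarrow K_{l+1}$$
extends over $B\times\CP^2$. Then the Hurewicz map $\pi_d(K)\otimes\Q\to H_d(K;\Q)$ is injective for $d\le s$.
\end{lemma}

\begin{proof}
We use rational coefficients and put $\Pi_i=\pi_i(K)\otimes\Q$. Suppose that injectivity first fails in degree $d$, where $3\le d\le s$. Injectivity in lower degrees gives a map
$$\varphi:K\to G=\prod_{i<d}K(\Pi_i,i)$$
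inducing the identity on $\Pi_i$ for $i<d$. The Serre exact sequence contains
$$H_{d+1}(K)\longrightarrow H_{d+1}(G)\overset{\kappa}\longrightarrow\Pi_d\longrightarrow H_d(K),$$
so $\kappa\ne0$. The Pontryagin ring $H_*(G)$ is the free graded commutative algebra on $\Pi=\bigoplus_{i<d}\Pi_i$. Choose a product $v_1\cdots v_r$ of homogeneous elements of $\Pi$ with $\kappa(v_1\cdots v_r)\ne0$ and with $r$ minimal. Then $r\ge2$. If $|v_1|=|v_2|=2$, we may assume by polarization that $v_1=v_2$.

A map $\psi$ from a finite complex $T$ to $G$ is given by an element $\theta\in\bigoplus_i H^i(T)\otimes\Pi_i$, and $\psi_*x=\langle\exp\theta,x\rangle$. Let $B$ be a product of tori of dimensions $|v_1|-2$, $|v_2|-2$, $|v_3|,\dots,|v_r|$, with top classes $\tau_1,\dots,\tau_r$. Thus $\dim B=d-3$. Take $T=B\times\CP^2$ and
$$\theta=\xi\tau_1\otimes v_1+\xi\tau_2\otimes v_2+\theta_0,\qquad\theta_0=\sum_{i\ge3}\tau_i\otimes v_i.$$
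Then $\psi_*[T]$ is a nonzero multiple of $v_1\cdots v_r$.

Give $T$ its standard product cell structure, and let $T^\circ$ be the complement of the top cell. The restriction $\psi|_{T^\circ}$ lifts to the rationalization $K_\Q$. The successive obstructions to lifting it further to $K$ lie in groups $H^i(T^\circ;\mathbb Z)\otimes\Gamma$, with $i>0$ and $\Gamma$ torsion. For each $a\ge1$, there is a cellular self-map of $T$ acting by $a^i$ on $H^i$. Composing with such maps kills these obstructions, and only rescales the $v_i$. So we may assume that $\psi|_{T^\circ}$ lifts to a map $g^\circ:T^\circ\to K_j$. Let $\alpha\in\Pi_d$ be the image under $g^\circ$ of the attaching map of the top cell. Then $\alpha=\pm\kappa\psi_*[T]\ne0$.

Apply the hypothesis to $g=g^\circ|_{B\times S^2}$. The resulting map $B\times S^2\to K$ has two extensions. One is given on $T^\circ$ by $(g^\circ,\beta)$. Since $\beta$ is defined on all of $T$, it still sends the attaching map to $\alpha$. Its composite with $\varphi$ extends to some $\psi':T\to G$, because $\pi_d(G)=0$, and $\kappa\psi'_*[T]=\pm\alpha$. The other extension is defined on all of $T$, so its composite $\psi''$ with $\varphi$ has $\kappa\psi''_*[T]=0$.

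The maps $\psi'$ and $\psi''$ agree on $B\times S^2$. So they are given by elements $\theta_0+\xi\theta_1+\xi^2\theta_2'$ and $\theta_0+\xi\theta_1+\xi^2\theta_2''$, and
$$\psi'_*[T]-\psi''_*[T]=\bigl\langle(\theta_2'-\theta_2'')\exp\theta_0,[B]\bigr\rangle.$$
Since $\tau_i^2=0$ for $i\ge3$, this is a sum of products of at most $r-1$ elements of $\Pi$. By minimality, $\kappa$ vanishes on it. Hence $\alpha=0$, a contradiction.
\end{proof}

Finiteness of $\pi_1(F)$ is used only in the following lemma.

\begin{lemma}\label{sphere}
Suppose that $\pi_1(F)$ is finite and $m\ge2$. There is a layer $W$, of arbitrarily small size and arbitrarily large dimension, with a map $S^{2m}\to X(W)$ whose intersection number with a fiber is nonzero.
\end{lemma}

\begin{proof}
Start from $W_0$ with $t_+$ small. Apply Lemma~\ref{flip} repeatedly to get layers $W_1,W_2,\dots$, with $\dim W_1$ large and with a small total increase in size. Let $K_j$ be obtained from the universal cover of $X^\circ(W_j)$ by killing the homotopy groups above degree $2m+1$. Lemma~\ref{flip} gives maps $K_j\times P\to K_{j+1}$. At each stage there are only countably many homotopy classes of maps $B\times S^2\to K_j$ with $\dim B\le2m-4$. By a diagonal enumeration, we can arrange that each of them is treated at some later stage. Lemma~\ref{hur} then applies, with $s=2m-1$.

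The universal cover of $F\setminus U_0$ is a compact oriented manifold bounded by $|\pi_1(F)|$ spheres. Their sum $\alpha\in\pi_{2m-1}(K_0)$ is null-homologous. By Lemma~\ref{hur}, $a\alpha$ vanishes in $\pi_{2m-1}(X^\circ(W_j))$ for some $j\ge1$ and $a\ge1$. So there is a map to $X^\circ(W_j)$ from $S^{2m}$ minus $a|\pi_1(F)|$ disks, taking each boundary sphere onto $\partial U_0\times\pt$, all with the same orientation. Fill in the disks with copies of $U_0\times\pt$. The intersection number with a fiber is $\pm a|\pi_1(F)|$.
\end{proof}

It remains to turn this sphere into a Gromov--Witten invariant. From now on, $m\ge2$, $B$ is a complex torus of complex dimension $k(m-1)$, $Z=B\times S^2$, and $\gamma=[\pt\times S^2]$. Let $Z_k=B\times(S^2)^k$, with its $k$ projections $e_i:Z_k\to Z$. Note that $\dim_\C Z_k=km$. Put $c=(k-1)(m-1)+2$.

\begin{proposition}\label{gw}
Let $(M_0,\Omega)$ be a closed connected semifree Hamiltonian $S^1$ manifold of complex dimension $n$, with $[\Omega]$ integral. Let its minimum be $F$, at level $0$, and let its maximum be a submanifold $X$ of real codimension two, at level $T$. Assume that $[T-3,T)$ contains no critical value. Let $Z$ be embedded in $X$, so that $\Omega|_Z$ is a product K\"ahler form with $\Omega(\gamma)=1$. Let $\mathcal U$ be an invariant open set meeting $F$ in a ball $U$, and let $\rho:\mathcal U\to U$ be a proper invariant submersion which is the identity on $U$. Assume:
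\begin{enumerate}
\item[(a)] For some invariant tame $J$, the gradient flow preserves the fibers of $\rho$, and each $J$-sphere of area at most $kT+1$ which meets $\mathcal U$ lies in a fiber.
\item[(b)] The normal bundle of $X$ has degree zero on $\gamma$, the complex codimension $r$ of $Z$ in $X$ exceeds $km$, and
$$c_1(M_0)(\gamma)=(k-1)n+3-k(c+1).$$
\item[(c)] $D=\int_{Z_k}\prod_i e_i^*\phi\ne0$, where $\phi$ is the Poincar\'e dual of a fiber of $\rho$.
\end{enumerate}
Then a small equivariant blow-up $\pi:M\to M_0$ along $Z$ has a nonzero $k$-point invariant $\langle\pt,\dots,\pt\rangle_A^M$.
\end{proposition}

\begin{proof}
\emph{The class.} The action on $M$ is semifree. Above the level $T-3$ it has two fixed components. One is the maximum $\widetilde X$, the blow-up of $X$. The other is a copy of $Z$ just below it, with one weight $-1$ and $r$ weights $+1$. Let $\ell$ be the class of a line in a fiber of $\pi$. It is also the class of the gradient spheres from $Z$ to $\widetilde X$. Define $\lambda$ by requiring that a gradient sphere from $F$ to $\widetilde X$ have class $\lambda+\ell$. A possibly broken gradient sphere from $F$ to $Z$ then has class $\lambda$. Regard $\gamma$ as a class in the fixed copy of $Z$, and call the pairing with $\pi^*[\Omega]$ the \emph{degree}. Using $r-1=n-m-c$, we have
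$$\begin{array}{c|ccc}
 &\lambda&\ell&\gamma\\ \hline
\deg&T&0&1\\
{}[\widetilde X]&0&1&0\\
c_1(M)&c&r&c_1(M_0)(\gamma)
\end{array}$$
Set $A=k\lambda+\gamma$. By (b), the complex virtual dimension $n-3+k+c_1(A)$ is $kn$.

\emph{The almost complex structure.} Change $J$ in $\{H>T-1\}$ so that near $Z$ it is the structure defined on the normal bundle of $Z$ by an invariant unitary connection and the product complex structure of $Z$. Flowing down identifies $X$ with the quotient at level $T-2$. Composing with $\rho$, we get a proper submersion $f$ from an open subset of $X$ to $U$, whose fibers are dual to $\phi|_X$. A small change of $J$ in $\{T-2<H<T-1\}$ alters this identification by an arbitrary small isotopy. By transversality, we can therefore assume that the descending flow line from almost every point of $Z$ ends on $F$.

This $J$ lifts to $M$ so that $\pi$ is holomorphic. The blow-up form is $\pi^*\Omega+\epsilon\omega'$, where $\omega'$ is supported near the exceptional divisor and is positive on the fibers of $\pi$ \cite{Mc}. It tames the lift when $\epsilon$ is small. All $J$-spheres in $M$ have nonnegative integer degree, and those of degree zero lie in fibers of $\pi$.

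Fix disjoint closed balls $U_1,\dots,U_k\subset U$. The sets $f^{-1}(U_i)$ are compact and disjoint. Now perturb $J$ invariantly near $\widetilde X$, above the level of $Z$, so that all simple spheres in $\widetilde X$ are regular as curves in $\widetilde X$. By Gromov compactness, the following hold for curves of area at most that of $A$, if the perturbation is small.
\begin{itemize}
\item[(i)] Degrees are nonnegative, and a nonconstant sphere of degree zero represents a positive multiple of $\ell$.
\item[(ii)] Two gradient spheres which cross the level $T-2$ over different balls $U_i$ do not meet, and are not joined by a chain of spheres of degree zero.
\end{itemize}

\emph{The fixed stable maps.} Choose $(x_1,\dots,x_k)\in\prod U_i$ generically. Let $u$ be a fixed stable map in class $A$ sending the $i$th marked point to $x_i$. By (a), the connected component of $u^{-1}\{H\le T-2\}$ containing this marked point maps into $\rho^{-1}(x_i)$. So these $k$ connected components are distinct. Let $C_i$ be the union of the irreducible components which meet the $i$th one. Since the domain is connected, $C_i$ climbs from $F$ to $Z\cup\widetilde X$, and so $\deg C_i\ge T$.

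The total degree is $kT+1$, and a component crossing the level $T-2$ has degree at least $3$. Hence each $C_i$ has exactly one such component, and there are no others. By (ii), the rest of the curve contains a component $C$ of positive degree. It follows that $\deg C=1$ and $\deg C_i=T$. Thus $C$ is simple, each $C_i$ is a possibly broken gradient sphere of class $\lambda$ or $\lambda+\ell$, and all other components have degree zero. The component $C$ lies in $\widetilde X$ or in $Z$.

Suppose that $C\subset\widetilde X$. For each $i$, the path from the $i$th marked point to $C$ uses a gradient sphere ending on $\widetilde X$, and by (ii) these spheres are distinct. So $[C]=\gamma-j\ell$ with $j\ge k$. The simple spheres of this class in $\widetilde X$, with $k$ not necessarily distinct marked points, form a manifold of half-dimension
$$(n-1)-3+k+c_1(M)(\gamma)-j(r-1)=km-1-(j-k)(r-1).$$
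This is negative if $j>k$. If $j=k$, then $u$ has no other nonconstant component in $\widetilde X$, so each $x_i$ is joined to a point of $C$ by a possibly broken flow line. Flowing down from $\widetilde X$ to the level $T-2$ and applying $\rho$ gives a map which is smooth on the submanifold of points flowing to $Z$, and also on its complement. So $(x_1,\dots,x_k)$ lies in a countable union of smooth images of manifolds of real dimension $2km-2$. A generic point of $U^k$ does not.

Therefore $C\subset Z$, and $C$ is a sphere $\{b\}\times S^2$. Since $A\cdot\widetilde X=0$, there are no components of class a positive multiple of $\ell$, and every $C_i$ ends on $Z$. So $u$ determines a point $y\in Z_k$ with $f(e_i(y))=x_i$ for all $i$. The map $(f\circ e_1,\dots,f\circ e_k)$ is a proper map, of degree $D$, from an open subset of $Z_k$ to $U^k$. For generic $x_i$ there are finitely many such $y$, they are regular points, and the flow lines descending from all the $e_i(y)$ end on $F$. Conversely, each such $y$ gives exactly one fixed stable map. It consists of the sphere $C$ with $k$ unbroken gradient spheres attached at distinct points, and it has no automorphisms.

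\emph{The contributions.} Along a gradient sphere from $F$ to $z\in Z$, the invariant part of the linearized Cauchy--Riemann equation is a linear ordinary differential equation on the flow line. Since $F$ has no negative weights, the operator is onto and all solutions are bounded at the lower end. The solutions bounded at both ends form an extension of $T_zZ$ by the negative normal line at $z$, which accounts for reparametrization. This description persists when the operator is deformed to its complex linear part. The spheres $\{b\}\times S^2$ are regular in $Z$. Hence, near our stable maps, $\mathcal M^{S^1}$ is cut out transversally and is an open subset of $Z_k$ with its complex orientation.

The fiber of $N^{vir}$ at one of these maps is a virtual representation of $S^1$ with no trivial summand. By the index theorem, it is determined by the weights at $F$ and $Z$ and by the degrees on $\gamma$ of the two weight bundles normal to $Z$. So it is the same at all of them. Finally, $[x_i]$ restricts on $F$ to the point class times the $(n-m)$th power of the equivariant parameter. Lemma~\ref{loc} now shows that $\langle\pt,\dots,\pt\rangle^M_A$ is a nonzero multiple of $D$.
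\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Both (2) and (3) imply (1), by the theorems of Pieloch and Li. Assume (1). If $m\le1$, then $F$ is a point or a sphere, and (3) is clear. For (2), take $\CP^1$ in the first case. In the second, take the Hirzebruch surface with a section of square $k-1$, with the fiberwise action, and let $A$ be the class of that section. So let $m\ge2$.

First, we construct a closed manifold $M_0$. Let $U$ be a smaller concentric ball in $U_0$. By monotonicity, there is an $\hbar>0$ such that every nonconstant proper holomorphic curve in $U_0$ which meets $U$ has area at least $\hbar$. Take a layer $W$ as in Lemma~\ref{sphere}, of size less than $\hbar/(10k)$, and with $n_0=\dim_\C W$ large compared with $k$ and $m$. Put
\begin{equation}\label{N}
N=(k-1)n_0+4-k(c+3),\qquad n=n_0+2N.
\end{equation}
Multiply $W$ and $V$ by $(\CP^N,a\FS)\times(\CP^N,2ka\FS)$, where $a>0$ is small and rational. Cut the result from above at a positive level beyond all critical values. Cut it from below at $H-\sum a_i\mu_i\ge-t_1$, where the sum runs over all the projective factors, old and new, and $t_1$ is slightly larger than $\sum a_i$. The second cut lies in the product region $H<0$.

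We get a closed semifree Hamiltonian $S^1$ manifold $(M_0,\omega)$, whose moment image has length less than $\hbar/(5k)$. Its minimum is $(F,\omega_F)$, with trivial normal bundle. Its maximum is $X=X(W)\times\CP^N\times\CP^N$, with normal bundle pulled back from $X(W)$. It contains $\overline U_0\times\overline V$, where $\overline V$ is closed. Let $\rho$ be the projection of $\mathcal U=U\times\overline V$ to $U$, and let $J$ be an invariant compatible almost complex structure which is a product on $U_0\times\overline V$, standard on $U_0$. The gradient flow preserves the fibers of $\rho$. A $J$-sphere which meets $\mathcal U$ and does not lie in a fiber has area at least $\hbar$.

Next, we make the form integral. Write $\omega_1,\omega_2$ for the forms $\FS$ on the last two factors of $X$. The equation $\mu=1$ on the last factor defines a divisor in $M_0$ which misses $F$. So there is an invariant closed form $\theta$ with integral class, such that $\theta|_F=0$ and $\theta|_X=-\omega_2$. By Dirichlet's approximation theorem, there are integers $L\to\infty$, with $La$ an integer, and classes $[\chi_L]\to0$, such that $L[\omega]+[\chi_L]$ is integral. The values of $[\chi_L]$ on the lines of the last two factors are integers, so they vanish for large $L$. We can therefore choose invariant closed representatives $\chi_L\to0$ whose restrictions to $X$ are pulled back from $X(W)$. Set
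$$\Omega_s=L\omega+\theta+s\chi_L\quad(0\le s\le1),\qquad\Omega=\Omega_1.$$
For large $L$, these forms tame $J$, and the moment map of $\Omega$ is $LH+O(1)$. So $[T-3,T)$ contains no critical value, and $kT+1\le L\hbar/5+O(1)$. A $J$-sphere of $\omega$-area at least $\hbar$ has $\Omega$-area at least $L\hbar/2$. This proves condition (a) of Proposition~\ref{gw}.

Next, we embed $Z$. Take $B$ to be a product of $k$ abelian varieties of complex dimension $m-1$, with top classes $\tau_1,\dots,\tau_k$, and let $\eta$ be an integral K\"ahler form on $B$. Collapse each factor to $S^{2m-2}\subset\Omega^2S^{2m}$, and multiply these $k$ maps in the double loop space. The adjoint map $Z\to S^{2m}$ pulls the generator back to $\pm(\sum\tau_i)\xi$. Composing with the map of Lemma~\ref{sphere}, we get a map $g:Z\to X(W)$, which we take to be smooth. It is zero on $H^2$, and it pulls the dual of a fiber back to $d(\sum\tau_i)\xi$ for some $d\ne0$.

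Write $\Omega|_X=\Omega'+La\,\omega_1+L'\omega_2$, where $\Omega'$ is a form on $X(W)$ and $L'=2kLa-1$. Let $g_1:Z\to\CP^N$ be an embedding which pulls $[\FS]$ back to $2k\xi$. Let $\omega_Z=L'\eta+\omega_{S^2}$, where $\omega_{S^2}$ has area $1$. The form
$$(\omega_Z-g^*\Omega'-La\,g_1^*\FS)/L'$$
has the integral class $[\eta]-\xi$. By Lemma~\ref{NR}, it equals $g_2^*\FS$ for some $g_2:Z\to\CP^N$. Then $(g,g_1,g_2)$ embeds $Z$ in $X$, with $\Omega|_Z=\omega_Z$. The normal bundle of $X$ has degree zero on $\gamma$, and by \eqref{N}
$$c_1(M_0)(\gamma)=(2k-1)(N+1)=(k-1)n+3-k(c+1).$$
Since $n$ is large, (b) holds. Condition (c) holds with $D=k!\,d^k$. So the blow-up $M$ of $(M_0,\Omega)$ along $Z$ has a nonzero $k$-point invariant.

The form $\Omega_s|_Z$ differs from $\omega_Z$ by $(1-s)g^*\chi_L$, and $g$ does not depend on $L$. So, for large $L$, the submanifold $Z$ is symplectic for every $\Omega_s$. Blowing up in this family and using deformation invariance, we may replace $\Omega$ by $\Omega_0/L$. This form restricts to $\omega_F$ on the minimum, which proves (2).

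Finally, let the circle act diagonally on $M\times S^2$, where the area of $S^2$ exceeds the length of the moment image of $M$. This action is semifree. The quotient just above the minimum is $F\times\CP^{n-m}$ with a product form, because $F$ has trivial normal bundle. The quotient at the middle level is $M$. This proves (3).
\end{proof}

\begin{remark}
The weights $(-1,-1,2,1)$ behind Lemma~\ref{flip} are those of the Francia flip of algebraic threefolds. In algebraic geometry one can only flip a holomorphic curve which is already present. Lemma~\ref{model} allows a flip along an isotropic sphere, and this is the source of the flexibility. Because of the limit taken in Lemma~\ref{sphere}, the proof gives no explicit bound on $\dim M$. It also does not decide which simply connected $F$ are stably birational to a projective space.
\end{remark}

\end{document}
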